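\documentclass[12pt]{amsart}

\usepackage{amsthm, amsmath, amssymb, fullpage}
\usepackage{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\al}{\alpha}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mH}{\mathcal{H}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Absolute convergence separates the Agler class from the Schur class}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that in three or more variables the Schur-Agler class of the polydisk has an absolute convergence property that the Schur class lacks. There are weights $w_\al\geq 0$ such that $\sum w_\al |f_\al|\leq 1$ for every Schur-Agler function $f$, while the sum diverges for some function in the polydisk algebra. This answers a question of Knese. We also solve the de Leeuw-Kahane-Katznelson majorization problem for the Agler norm in every dimension $d\geq 2$. The least Agler norm needed to majorize an arbitrary unit vector of $\ell^2$ supported in degrees at most $N$ has exact order $(\log N)^{(d-2)/2}$.
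\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article studies what von Neumann's inequality says about the absolute values of the Taylor coefficients of a function $f(z)=\sum_{\al\in\N^d} f_\al z^\al$ on the polydisk $\D^d$. Here $\N=\{0,1,2,\dots\}$.

The \emph{Schur class} $\Sz_d$ consists of the analytic functions with $\|f\|_\infty=\sup_{\D^d}|f|\leq 1$. The \emph{Agler norm} is
\[
\|f\|_A=\sup_T \|f(T)\|,
\]
where $T$ ranges over $d$-tuples of commuting strict contractions on Hilbert space. Its unit ball $\mA_d\subseteq \Sz_d$ is the \emph{Schur-Agler class}, or Agler class. The two norms agree for $d\leq 2$ by the theorems of von Neumann \cite{vN} and And\^o \cite{Ando}. Varopoulos \cite{varo} showed that they differ for $d\geq 3$.

Knese \cite{Knese} asked whether Agler functions have absolute convergence properties that other Schur functions do not. He tested this with the Bohr radius, and found that it has the order $\sqrt{(\log d)/d}$ for both classes; see \cite{AMP} for related radii. Our first result gives a positive answer to his question in every dimension in which the classes differ.

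\begin{theorem}\label{separate}
Let $d\geq 3$. There are numbers $w_\al\geq 0$ and a function $g\in\Sz_d$, continuous on $\overline{\D}^d$, such that
\[
\sum_\al w_\al |f_\al|\leq 1 \quad\text{for all } f\in\mA_d,
\qquad\text{but}\qquad
\sum_\al w_\al |g_\al|=\infty .
\]
\end{theorem}

In particular, every analytic $f$ with $|f_\al|\geq |g_\al|$ for all $\al$ has infinite Agler norm. It was a long-standing problem whether von Neumann's inequality for three commuting contractions holds up to a constant (see \cite{hartz}), and a negative answer appears in the recent preprint \cite{triples}. Theorem \ref{separate} strengthens that conclusion, since no change of the arguments of the coefficients of $g$, and no increase in their moduli, restores the inequality. Our proof does not use \cite{triples}.

Next, we determine how strong the restriction on the coefficients is. De Leeuw, Kahane and Katznelson \cite{dLKK} proved that every square summable sequence is majorized by the Fourier coefficients of a continuous function. Kislyakov \cite{Kis} proved the same for the Taylor coefficients of functions in the disk and bidisk algebras. So for $d\leq 2$, Parseval's identity is up to a constant the only restriction on the size of the coefficients of an Agler function.

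Define the \emph{majorization constant} $M_d(N)$ to be the infimum of the numbers $M$ with the following property: for every array $a=(a_\al)_{|\al|\leq N}$ there is an analytic $f$ on $\D^d$ with
\[
|f_\al|\geq |a_\al| \text{ for } |\al|\leq N
\qquad\text{and}\qquad
\|f\|_A\leq M\|a\|_{\ell^2}.
\]
We write $X\lesssim Y$ if $X\leq cY$ for a constant $c$ depending only on $d$, and $X\asymp Y$ if also $Y\lesssim X$.

\begin{theorem}\label{sharp}
For $d\geq 2$ and $N\geq 2$,
\[
M_d(N)\asymp (\log N)^{\frac{d-2}{2}}.
\]
\end{theorem}

The case $d=2$ is Kislyakov's theorem. For comparison, the Kahane-Salem-Zygmund inequality (\cite{Kahane}, Chapter 6) says that for independent random signs
\begin{equation}\label{KSZ}
\mathbb{E}\,\Big\|\sum_{|\al|\leq N}\pm a_\al z^\al\Big\|_\infty\lesssim \sqrt{\log N}\,\|a\|_{\ell^2}.
\end{equation}
Thus the analogue of $M_d(N)$ for the supremum norm is $O(\sqrt{\log N})$ in every dimension. We do not determine the order of that constant here.

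For the Agler norm, majorization fails even under a stronger summability assumption. We have not tried to optimize the exponent below.

\begin{corollary}\label{ellp}
If $d\geq 3$ and $p>28/15$, then some element of $\ell^p(\N^d)$ is not majorized by the coefficients of any function of finite Agler norm.
\end{corollary}

These results rest on the following coefficient inequality.

\begin{theorem}\label{ineq}
Let $d\geq 3$ and $n\geq 2$, and let $q$ be the power of $2$ with $n^{2d}\leq q<2n^{2d}$. There is a set $\Lambda_n\subset\N^d$ of $q^2\binom{n+d-1}{d-1}$ multi-indices, all with $\log|\al|\lesssim n$, such that
\[
\sum_{\al\in\Lambda_n}|f_\al|\lesssim q\sqrt{n}\qquad\text{for all } f\in\mA_d .
\]
\end{theorem}

Cauchy-Schwarz gives only a bound of order $q\,n^{(d-1)/2}$ for this sum.

To prove Theorem \ref{ineq} we use the transfer function realization to express $f_\al$ as the flux of a flow from $0$ to $\al$ in the lattice $\N^d$. The flux may be measured across any cut between these two points. We choose the cuts so that different parts of $\Lambda_n$ involve nearly disjoint parts of the realization. The remaining overlap is harmless because $\Lambda_n$ is sparse. Sparseness plays a similar role in Dixon's examples \cite{dixon}, which use partial Steiner systems and in which the degree is fixed while $d\to\infty$.

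The upper bound in Theorem \ref{sharp} is the easier half. It combines results of Kislyakov-Xu \cite{KX} and Hartz \cite{hartz} with the iteration of \cite{dLKK}.

\section{Three consequences of the transfer function realization}\label{sec:tfr}

Fix $f\in\mA_d$. By Agler's theorem \cite{Agler, AMbook} there are a Hilbert space $\mH=\mH_1\oplus\cdots\oplus\mH_d$ and a contraction $V=\begin{pmatrix}A&B\\C&D\end{pmatrix}$ on $\C\oplus\mH$ such that
\[
f(z)=A+BP(z)(I-DP(z))^{-1}C .
\]
Here $P(z)=\sum_s z_sP_s$, and $P_s$ is the projection onto $\mH_s$. Put
\[
E(z)=(I-DP(z))^{-1}C=\sum_\beta E_\beta z^\beta,
\qquad
F(z)=B(I-P(z)D)^{-1}=\sum_\gamma F_\gamma z^\gamma .
\]
These functions take values in $\mH$ and in its dual, respectively. Write $E^s=P_sE$ and $F^s=FP_s$. Let $e_1,\dots,e_d$ be the standard basis vectors, and treat coefficients with an index outside $\N^d$ as zero. Then $E_0=C$ and $F_0=B$, and for nonzero $\al,\beta,\gamma\in\N^d$
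\begin{equation}\label{recursion}
E_\beta=D\sum_s E^s_{\beta-e_s},
\qquad
F_\gamma=\sum_s F^s_{\gamma-e_s}D,
\qquad
f_\al=B\sum_s E^s_{\al-e_s}.
\end{equation}

The first lemma is the flux formula.

\begin{lemma}\label{flux}
Let $\al\neq 0$, and let $\chi$ be any function on $\{\beta:0\leq\beta\leq\al\}$ with $\chi(0)=0$ and $\chi(\al)=1$. Then
\[
f_\al=\sum_{s=1}^d\ \sum_{\beta+\gamma+e_s=\al}\big(\chi(\beta+e_s)-\chi(\beta)\big)F^s_\gamma E^s_\beta .
\]
\end{lemma}

\begin{proof}
The coefficient of $\chi(\beta)$ on the right is
\[
\sum_s F_{\al-\beta}E^s_{\beta-e_s}-\sum_s F^s_{\al-\beta-e_s}E_\beta .
\]
If $\beta\neq 0,\al$, then by \eqref{recursion} both sums equal $\sum_{s,t}F^s_{\al-\beta-e_s}DE^t_{\beta-e_t}$. If $\beta=\al$, the first sum is $f_\al$ and the second is zero.
\end{proof}

Define two measures and a function on $\N^d$ by
\[
\mu(\beta)=\sum_s\frac{\|E^s_\beta\|^2}{\beta_s+1},
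\qquad
\nu(\gamma)=\sum_s\frac{\|F^s_\gamma\|^2}{\gamma_s+1},
\qquad
\pi(\beta)=\sum_t\log(\beta_t+1).
\]

\begin{lemma}\label{energy}
If $\pi$ maps a set $X\subset\N^d$ into an interval of length $l$, then $\mu(X),\nu(X)\leq 2(l+1)$.
\end{lemma}

\begin{proof}
The spaces $\mH_s$ are orthogonal and $\|D\|\leq 1$, so \eqref{recursion} gives
\[
\sum_s\|E^s_\beta\|^2\leq\sum_s\|E^s_{\beta-e_s}\|^2\qquad(\beta\neq 0).
\]
Also $\sum_s\|E^s_0\|^2\leq 1$. Sum these inequalities over the finite set $\{\pi\leq\tau\}$, where $\tau\geq 0$, and cancel common terms. This gives
\[
\sum_s\ \sum_{\pi(\beta)\leq\tau<\pi(\beta+e_s)}\|E^s_\beta\|^2\leq 1 .
\]
The difference $\pi(\beta+e_s)-\pi(\beta)$ lies between $(\log 2)/(\beta_s+1)$ and $\log 2$. Integrating in $\tau$ over an interval of length $l+\log 2$ therefore yields $\mu(X)\log 2\leq l+\log 2$. The proof for $\nu$ is the same.
\end{proof}

Call a function on $\N^d$ \emph{simple} if it is a sum of $O(1)$ products $\prod_t\xi_t(\beta_t)$ in which each sequence $\xi_t$ has supremum and total variation $O(1)$. In all our uses these bounds depend only on $d$. A product of two simple functions is simple. All $L^p$ norms are taken on $\T^d$ with normalized Lebesgue measure unless stated otherwise.

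\begin{lemma}\label{Lfour}
Let $U_1,\dots,U_d\geq 1$, and let $\xi$ be a simple function supported in the box $\{\beta:\beta_t<U_t\text{ for all }t\}$. Then
\[
\Big\|\sum_\beta\xi(\beta)E^s_\beta z^\beta\Big\|_{L^4}\lesssim\sqrt{U_s},
\]
and the same holds with $F^s$ in place of $E^s$.
\end{lemma}

\begin{proof}
We have
\[
V\begin{pmatrix}1\\ P(z)E(z)\end{pmatrix}=\begin{pmatrix}f(z)\\E(z)\end{pmatrix},
\qquad
\begin{pmatrix}1& F(z)P(z)\end{pmatrix}V=\begin{pmatrix}f(z)&F(z)\end{pmatrix}.
\]
Since $V$ is a contraction, $\sum_s(1-|z_s|^2)\|E^s(z)\|^2\leq 1$, and likewise for $F$. So the function $E^s(e^{-1/U_1}z_1,\dots,e^{-1/U_d}z_d)$ has norm $\lesssim\sqrt{U_s}$ at every point of $\T^d$.

The polynomial in the statement is obtained from this function by the Fourier multiplier $\xi(\beta)\prod_te^{\beta_t/U_t}$. This multiplier is simple, because the exponentials may be restricted to the box. Simple multipliers are bounded on Hilbert space valued $L^4$, by summation by parts and the M.~Riesz projection theorem in each variable.
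\end{proof}

\section{A coefficient inequality for the Agler class: Theorem \ref{ineq}}\label{sec:ineq}

We first construct $\Lambda_n$. Write $q=2^J$ and set
\[
\kappa=d+5,\qquad h=20d,\qquad R=(4q^2)^h .
\]
Note that $\log(Rq)\lesssim\log n$.

Bose and Chowla \cite{BC} showed that for each prime $p$ there are $p$ integers in $[1,p^h)$ such that a sum of $h$ of them, with repetition allowed, determines its summands up to order. Take a prime $p$ between $q^2$ and $2q^2$, and assign distinct integers $b(r)$ from such a set to the points $r=(r_1,r_2)\in\{0,\dots,q-1\}^2$. Any sum of $h$ of the numbers $b(r)$ is less than $R$.

Let $K=\{k\in\N^d:|k|=n\}$. For $k\in K$ and $r$ as above, define $\al(k,r)\in\N^d$ by
\[
\al_t(k,r)=\kappa^{k_t}\big(R(4q+r_1+tr_2)+b(r)\big),\qquad t=1,\dots,d .
\]
Let $\Lambda_n$ be the set of all $\al(k,r)$. With $N_t=\kappa^{k_t}Rq$ we have
\begin{equation}\label{size}
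4N_t\leq\al_t(k,r)<\kappa N_t .
\end{equation}
For fixed $k$ and $t$, the numbers $\al_t(k,r)$ are distinct multiples of $\kappa^{k_t}$. Together with \eqref{size}, this shows that the $\al(k,r)$ are all distinct. So $\Lambda_n$ has the size and degree claimed in Theorem \ref{ineq}.

For fixed $k$, a sum of $h$ of the vectors $\al(k,r)$ determines the corresponding sum of the $b(r)$, and hence its summands. As in Rudin \cite{Rudin}, expanding the $h$-th power and applying Parseval's identity gives
\begin{equation}\label{Lambdap}
\Big\|\sum_rc_rz^{\al(k,r)}\Big\|_{L^{2h}}\leq (h!)^{\frac{1}{2h}}\Big(\sum_r|c_r|^2\Big)^{1/2}.
\end{equation}

Next we choose the cuts. Fix $f\in\mA_d$ and keep the notation of Section \ref{sec:tfr}. For $k\in K$ and $\beta\in\N^d$, let $m_1(\beta)\leq m_2(\beta)$ be the two smallest entries of the list $\beta_1/N_1,\dots,\beta_d/N_d$. Like $N_t$, they depend on $k$. Let
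\[
\Omega(k)=\{\beta\in\N^d:\beta_t<\kappa N_t\text{ for all }t\}.
\]
For $0\leq j\leq J$ let
\[
W_j(k)=\{\beta\in\Omega(k):2^{-j-1}\leq m_2(\beta)\leq\kappa2^{-j}\},
\]
where the lower bound is omitted if $j=J$.

\begin{lemma}\label{cut}
For $k\in K$, $0\leq j\leq J$ and $1\leq s\leq d$, there are two pairs $(u,v)$ of polynomials, with values in $\mH$ and its dual respectively, that have the following properties.
\begin{enumerate}
\item The coefficients of $u$ and $v$ are supported in $W_j(k)$, and they satisfy $\|u_\beta\|^2\leq\mu(\beta)$ and $\|v_\gamma\|^2\leq\nu(\gamma)$.
\item Applying a simple multiplier to $u$ or $v$ gives a polynomial of $L^4$ norm $\lesssim 1$.
\item For every $r$,
\begin{equation}\label{main}
|f_{\al(k,r)}|\lesssim\sum_{j,s,(u,v)}2^{j/2}\Big|\sum_{\beta+\gamma+e_s=\al(k,r)}v_\gamma u_\beta\Big| .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_j$ be the continuous function that equals $1$ on $[0,2^{-j}]$, equals $0$ on $[2^{1-j},\infty)$, and is linear in between. Let $\Phi(p_1,\dots,p_d)$ be the probability that at least two of $d$ independent events occur, when their probabilities are $p_1,\dots,p_d$. This polynomial is affine in each variable, and its partial derivatives take values in $[0,1]$ on the unit cube. Define
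\[
\phi_j(\beta)=\Phi\big(\theta_j(\beta_1/N_1),\dots,\theta_j(\beta_d/N_d)\big),\qquad 0\leq j\leq J,
\]
and put $\phi_{-1}=1$ and $\phi_{J+1}=0$. These functions are simple. For $0\leq j\leq J$ we have $\phi_j=1$ where $m_2\leq2^{-j}$, and $\phi_j=0$ where $m_2\geq2^{1-j}$. Set
\begin{equation}\label{Theta}
\Theta(\beta,\gamma)=\sum_{j=0}^J(\phi_{j-1}-\phi_j)(\beta)\,\phi_j(\gamma)
=\phi_0(\gamma)-\sum_{j=0}^J\phi_j(\beta)\,(\phi_j-\phi_{j+1})(\gamma).
\end{equation}

For $\al=\al(k,r)$ we apply Lemma \ref{flux} with $\chi(\beta)=\Theta(\beta,\al-\beta)$. This is allowed because $\chi(0)=0$, and $\chi(\al)=1-\phi_J(\al)=1$ by \eqref{size}. Put
\[
\psi_{j,s}(\beta)=2^{-j}N_s\big(\phi_j(\beta)-\phi_j(\beta+e_s)\big).
\]
If $\beta+\gamma+e_s=\al$, then the two expressions in \eqref{Theta} give
\begin{align*}
\chi(\beta+e_s)-\chi(\beta)
&=\big(\Theta(\beta+e_s,\gamma)-\Theta(\beta,\gamma)\big)+\big(\Theta(\beta,\gamma)-\Theta(\beta,\gamma+e_s)\big)\\
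&=\sum_{j=0}^J\frac{2^j}{N_s}\Big(\psi_{j,s}(\beta)(\phi_j-\phi_{j+1})(\gamma)+(\phi_{j-1}-\phi_j)(\beta)\psi_{j,s}(\gamma)\Big).
\end{align*}
For each $j$ and $s$ we have obtained two products $\xi(\beta)\eta(\gamma)$ that do not depend on $r$. Since $\beta,\gamma\leq\al$, we may set $\xi$ and $\eta$ equal to zero outside $\Omega(k)$.

The number $2^{-j}N_s$ is an integer. Hence $\psi_{j,s}$ is the indicator of $\{2^{-j}N_s\leq\beta_s<2^{1-j}N_s\}$ multiplied by $\partial_s\Phi$, evaluated at the numbers $\theta_j(\beta_t/N_t)$ with $t\neq s$. The function $\partial_s\Phi$ is the probability that exactly one of the other events occurs. So $2^{-j}\leq m_2\leq2^{1-j}$ on the support of $\psi_{j,s}$.

It follows that in both products $\xi$ and $\eta$ are simple, bounded by $1$, and supported in $W_j(k)$. Moreover $\beta_s<U$ on the support of $\xi$ and $\gamma_s<U'$ on the support of $\eta$, where $U$ and $U'$ are the integers $2^{1-j}N_s$ and $\kappa N_s$ in some order. Define
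\[
u_\beta=U^{-1/2}\xi(\beta)E^s_\beta,\qquad v_\gamma=(U')^{-1/2}\eta(\gamma)F^s_\gamma .
\]
Then (1) holds, (2) follows from Lemma \ref{Lfour}, and (3) follows from $2^j\sqrt{UU'}/N_s\lesssim2^{j/2}$.
\end{proof}

We also need to know how much the relevant sets overlap as $k$ varies.

\begin{lemma}\label{overlap}
The following estimates hold for $\mu$, and also with $\nu$ in place of $\mu$:
\begin{align}
\mu(\Omega(k))&\lesssim n &&(k\in K),\label{ov0}\\
\sum_{k\in K}\mu(W_j(k))&\lesssim(j+1)^{d-1}n &&(0\leq j<J),\label{ov1}\\
\sum_{k\in K}\mu\big(\{\beta\in\Omega(k):m_1(\beta)\geq2^{-i}\}\big)&\lesssim(i+1)^{d+1} &&(i\geq0).\label{ov2}
\end{align}
\end{lemma}

\begin{proof}
On $\bigcup_k\Omega(k)$ we have $0\leq\pi\lesssim n$. By Lemma \ref{energy} this union has measure $\lesssim n$, which proves \eqref{ov0}.

If $\beta\in W_j(k)$ with $j<J$, then $2^{-j-1}\leq\beta_t/N_t<\kappa$ for at least $d-1$ indices $t$. Given $\beta$, this leaves $O(j+1)$ choices for each corresponding $k_t$. The remaining entry of $k$ is determined by $|k|=n$. So $\beta$ lies in $O((j+1)^{d-1})$ of the sets $W_j(k)$, and \eqref{ov1} follows.

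In the same way, each $\beta$ lies in $O((i+1)^d)$ of the sets in \eqref{ov2}. On each of these sets, $\pi$ is within $O(i+1)$ of
\[
\sum_t\log N_t=n\log\kappa+d\log(Rq),
\]
which does not depend on $k$. By Lemma \ref{energy} their union has measure $O(i+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
We sum \eqref{main} over $k$ and $r$. It suffices to treat one value of $s$ and, for each $k$ and $j$, one of the two pairs $(u,v)$. Given $k$, call $\beta\in\N^d$ \emph{thin} if $\beta_t<\kappa^{k_t}$ for some $t$, that is, if $m_1(\beta)<1/(Rq)$. We split the inner sum in \eqref{main} according to whether one of $\beta,\gamma$ is thin.

\emph{Terms with a thin index.} Here we take absolute values term by term. By symmetry, assume that $\gamma$ is thin. Partition $W_j(k)$ into the sets
\[
W_{j,i}(k)=\{\beta\in W_j(k):\kappa2^{-i-1}<m_1(\beta)\leq\kappa2^{-i}\},\qquad j\leq i\leq J,
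\]
where the lower bound is omitted if $i=J$. Form a bipartite graph by joining $\beta\in W_{j,i}(k)$ to a thin $\gamma\in W_j(k)$ whenever $\beta+\gamma+e_s=\al(k,r)$ for some $r$.

Each $\beta$ has at most $d$ neighbors. Indeed, the condition $0\leq\gamma_t<\kappa^{k_t}$ determines $r$, because the numbers $\al_t(k,r)$ are distinct multiples of $\kappa^{k_t}$.

Each $\gamma$ has $O(2^{-i-j}q^2)$ neighbors. Indeed, for a neighbor $\beta$ there are $t\neq t'$ with $\beta_t\leq\kappa2^{-i}N_t$ and $\beta_{t'}\leq\kappa2^{-j}N_{t'}$. Given $\gamma$, $t$ and $t'$, this leaves $O(2^{-i}q)$ values for $r_1+tr_2$ and $O(2^{-j}q)$ values for $r_1+t'r_2$. These two integers determine $r$.

By Cauchy-Schwarz over the edges of the graph,
\begin{equation}\label{schur}
2^{j/2}\sum_{\text{edges}}\|v_\gamma\|\,\|u_\beta\|\lesssim q\,2^{-i/2}\sqrt{\mu(W_{j,i}(k))\,\nu(W_j(k))} .
\end{equation}
For $i<J$ we sum over $k$ using Cauchy-Schwarz, \eqref{ov1} and \eqref{ov2}. These terms contribute at most a constant times
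\[
q\sqrt n\sum_{0\leq j\leq i}2^{-i/2}(i+1)^d\lesssim q\sqrt n .
\]
For $i=J$, the right side of \eqref{schur} is $\lesssim n\sqrt q\leq q\,n^{1-d}$ by \eqref{ov0}. There are $O(n^{d-1}\log n)$ pairs $(k,j)$, so these terms contribute $O(q\log n)$.

\emph{Terms with no thin index.} Fix $k$ and $j$. Partition $\{0,\dots,q-1\}^2$ into $4^j$ squares $Q$ of side $2^{-j}q$, and pick a point $r_Q$ in each. Let $X_Q$ be the set of $\beta\in\N^d$ such that
\[
|\beta_t-\al_t(k,r_Q)|\leq2\kappa2^{-j}N_t\quad\text{for at least two indices }t .
\]
The indicator of $X_Q$ is simple, since it is $\Phi$ applied to indicators of intervals. Given $\beta$, any two of these inequalities determine $r_Q$ up to an error $O(2^{-j}q)$. So each $\beta$ lies in $O(1)$ of the sets $X_Q$.

Suppose that $r\in Q$, that $\beta,\gamma\in W_j(k)$, and that $\beta+\gamma+e_s=\al(k,r)$. For all $t$,
\[
|\al_t(k,r)-\al_t(k,r_Q)|\leq(d+2)2^{-j}N_t .
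\]
Since $\gamma_t\leq\kappa2^{-j}N_t$ for two indices $t$, we get $\beta\in X_Q$. In the same way $\gamma\in X_Q$.

Let $u_Q$ and $v_Q$ be the parts of $u$ and $v$ whose indices lie in $X_Q$ and are not thin. We have shown that for $r\in Q$, the remaining part of the inner sum in \eqref{main} is the coefficient of $z^{\al(k,r)}$ in the scalar polynomial $p_Q=z_sv_Qu_Q$. By Lemma \ref{cut}(2),
\[
\|p_Q\|_{L^2}\leq\|u_Q\|_{L^4}\|v_Q\|_{L^4}\lesssim1 .
\]
Pair $p_Q$ with $\sum_{r\in Q}c_rz^{\al(k,r)}$ for suitable unimodular $c_r$. H\"older's inequality and \eqref{Lambdap} give
\begin{align*}
\sum_{r\in Q}|(p_Q)_{\al(k,r)}|
&\lesssim2^{-j}q\,\|p_Q\|_{L^1}^{1-1/h}\|p_Q\|_{L^2}^{1/h}\\
&\lesssim2^{-j}q\Big(n^{1/4}\|u_Q\|_{L^2}\|v_Q\|_{L^2}+n^{(1-h)/4}\Big).
\end{align*}
In the last step we used $x^{1-1/h}\leq\tau x+\tau^{1-h}$ with $\tau=n^{1/4}$.

Let $Y(k)$ be the set of points of $\Omega(k)$ that are not thin. We multiply by $2^{j/2}$ and sum over the at most $q^2$ squares, using the bounded overlap of the sets $X_Q$. Summing also over $j$ and $k$, the total contribution is at most a constant times
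\[
q\sum_{j=0}^J2^{-j/2}\sum_{k\in K}\Big(n^{1/4}\sqrt{\mu(Y(k))\,\nu(Y(k))}+q^2n^{(1-h)/4}\Big).
\]
By \eqref{ov2} with $2^i=Rq$, the first terms add up to $O(q\,n^{1/4}(\log n)^{d+1})$. The second terms add up to $O(q)$, because $q^2\#K\lesssim n^{5d-1}$ and $h=20d$.

All contributions are $O(q\sqrt n)$, which proves the theorem.
\end{proof}

\section{Lower bound for the majorization constant: Theorem \ref{sharp}}

Parseval's identity gives $M_d(N)\geq1$. This is the lower bound when $d=2$ or when $N$ is bounded. For $d\geq3$ and large $N$, choose $n\asymp\log N$ so that $|\al|\leq N$ on $\Lambda_n$, and let $a$ be the indicator of $\Lambda_n$. Then $\|a\|_{\ell^2}\asymp q\,n^{(d-1)/2}$. If $|f_\al|\geq a_\al$ for all $\al$, Theorem \ref{ineq} gives
\[
\|a\|_{\ell^2}^2\leq\sum_{\al\in\Lambda_n}|f_\al|\lesssim q\sqrt n\,\|f\|_A .
\]
Therefore $M_d(N)\gtrsim n^{(d-2)/2}\asymp(\log N)^{(d-2)/2}$.

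\begin{proof}[Proof of Corollary \ref{ellp}]
Setting $z_4=\dots=z_d=0$ does not increase the Agler norm, so we may take $d=3$. Then $q\asymp n^6$ and $\#\Lambda_n\asymp n^{14}$. Choose $\sigma$ with $14/p<\sigma<15/2$, and put $a=\sum_n n^{-\sigma}1_{\Lambda_n}$, where $n$ runs over the powers of $2$. Then $a\in\ell^p$. By Theorem \ref{ineq}, any majorant $f$ of $a$ satisfies $\|f\|_A\gtrsim n^{15/2-\sigma}$ for all these $n$. Hence $\|f\|_A=\infty$.
\end{proof}

\section{Upper bound for the majorization constant: Theorem \ref{sharp}}

We use two known results. The first says that the couple $(H^2(\T^2),H^\infty(\T^2))$ is $K$-closed in $(L^2,L^\infty)$.

\begin{theorem}[Kislyakov-Xu \cite{KX}]\label{KXthm}
There is an absolute constant $c_0$ with the following property. If $G\in H^2(\T^2)$ and $G=G'+G''$ with $G'\in L^\infty(\T^2)$ and $G''\in L^2(\T^2)$, then some $H\in H^\infty(\T^2)$ satisfies
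\[
\|H\|_\infty\leq c_0\|G'\|_\infty
\quad\text{and}\quad
\|G-H\|_{L^2(\T^2)}\leq c_0\|G''\|_{L^2(\T^2)} .
\]
\end{theorem}

\begin{theorem}[Hartz \cite{hartz}, Section 2]\label{Hartzthm}
If a contraction $T$ commutes with operators $A_l,\dots,A_m$, where $0\leq l\leq m$, then
\[
\Big\|\sum_{j=l}^mA_jT^j\Big\|\leq\Big(\frac{m+1}{l+1}\Big)^{1/2}\sup_{z\in\D}\Big\|\sum_{j=l}^mA_jz^j\Big\| .
\]
\end{theorem}

Together they give an approximate form of the upper bound.

\begin{lemma}\label{approx}
Let $a\geq0$ be supported in $\{|\al|\leq N\}$, and let $0<\delta<1$. There are signs $\epsilon_\al=\pm1$ and a polynomial $g$ such that
\[
\sum_\al|g_\al-\epsilon_\al a_\al|^2\leq\delta^2\|a\|_{\ell^2}^2
\quad\text{and}\quad
\|g\|_A\lesssim\delta^{-1}(\log N)^{\frac{d-2}{2}}\|a\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
For $k=(k_3,\dots,k_d)\in\N^{d-2}$, let $G_k$ be the sum of the terms $\epsilon_\al a_\al z^\al$ with $2^{k_t}\leq\al_t+1<2^{k_t+1}$ for all $t\geq3$. Put $\sigma_k=\|G_k\|_{L^2}$. Only $O((\log N)^{d-2})$ of the $G_k$ are nonzero, and we discard the others. By Khintchine's inequality we can choose the signs so that $\|G_k\|_{L^4}\leq2\sigma_k$ for every $k$.

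Let $\lambda>0$. The restriction of $G_k$ to the set $\{|G_k|>\lambda\sigma_k\}$ has $L^2$ norm at most $4\sigma_k/\lambda$. For $z'\in\T^{d-2}$, let $H_k(\cdot,z')$ be the point nearest to $G_k(\cdot,z')$ in the closed convex set
\[
\{H\in H^2(\T^2):\|H\|_\infty\leq c_0\lambda\sigma_k\}.
\]
It depends continuously on $z'$. Applying Theorem \ref{KXthm} for each $z'$ and integrating gives $\|G_k-H_k\|_{L^2}\leq4c_0\sigma_k/\lambda$.

Now apply trapezoidal Fourier multipliers to $H_k$. In $z_1$ and $z_2$, use de la Vall\'ee Poussin multipliers equal to $1$ on $[-N,N]$. In $z_t$ for $t\geq3$, use the trapezoidal function of $\al_t+1$ that equals $1$ on $[2^{k_t},2^{k_t+1}]$ and vanishes outside $(2^{k_t-1},2^{k_t+2})$. These multipliers fix $G_k$, are contractive on $L^2$, and are uniformly bounded on $L^\infty$. We obtain an analytic polynomial $g_k$ with
\[
\|g_k\|_\infty\lesssim\lambda\sigma_k
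\quad\text{and}\quad
\|G_k-g_k\|_{L^2}\lesssim\sigma_k/\lambda .
\]
Its monomials satisfy $2^{k_t-1}<\al_t+1<2^{k_t+2}$ for $t\geq3$.

Given commuting contractions $T_1,\dots,T_d$, substitute $T_1$ and $T_2$ into $g_k$ using And\^o's inequality. Then substitute $T_3,\dots,T_d$ one at a time using Theorem \ref{Hartzthm}. This shows $\|g_k\|_A\lesssim\lambda\sigma_k$. For $g=\sum_kg_k$, Cauchy-Schwarz gives
\[
\|g\|_A\lesssim\lambda(\log N)^{\frac{d-2}{2}}\|a\|_{\ell^2}.
\]
Each monomial occurs in at most $3^{d-2}$ of the polynomials $G_k-g_k$, so $\|g-\sum_kG_k\|_{L^2}\lesssim\|a\|_{\ell^2}/\lambda$. Take $\lambda$ to be a large constant times $1/\delta$.
\end{proof}

We finish with the iteration of \cite{dLKK}. Let $a\geq0$ be supported in $\{|\al|\leq N\}$ with $\|a\|_{\ell^2}=1$. Put $c_m=\frac12+2^{-m-2}$ for $m\geq-1$, and start with $a^0=a$ and $f^{-1}=0$. Given $a^m$, apply Lemma \ref{approx} with $\delta=2^{-m-5}$ to get signs $\epsilon^m$ and a polynomial $g^m$. Then set
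\[
f^m=f^{m-1}+g^m,\qquad S_m=\{\al:|f^m_\al|<c_ma_\al\},\qquad a^{m+1}=2a1_{S_m}.
\]

For every $\al$ we have $|f^{m-1}_\al+\epsilon^m_\al a^m_\al|\geq c_{m-1}a_\al$. This is clear for $m=0$, and for $m\geq1$ it follows by considering $\al\in S_{m-1}$ and $\al\notin S_{m-1}$ separately. Hence $|g^m_\al-\epsilon^m_\al a^m_\al|\geq2^{-m-2}a_\al$ on $S_m$, and so
\[
\|a^{m+1}\|_{\ell^2}\leq2\cdot2^{m+2}\cdot2^{-m-5}\|a^m\|_{\ell^2}=\tfrac14\|a^m\|_{\ell^2}.
\]
It follows that $\|g^m\|_A\lesssim2^{-m}(\log N)^{(d-2)/2}$. Since $a$ has finite support, $S_m$ is empty for some $m$. For that $m$, the polynomial $2f^m$ majorizes $a$ and has Agler norm $\lesssim(\log N)^{(d-2)/2}$. This completes the proof of Theorem \ref{sharp}.

\section{A Schur function with no Agler majorant: Theorem \ref{separate}}

It is enough to treat $d=3$. For larger $d$ we extend the weights by zero, and use that $f(z_1,z_2,z_3,0,\dots,0)\in\mA_3$ whenever $f\in\mA_d$.

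We keep the notation of Section \ref{sec:ineq}, so now $\kappa=8$. We show that Schur functions violate the inequality of Theorem \ref{ineq}. The construction damps large values by outer functions in one variable, a device familiar from Bourgain's work on the disk algebra \cite{Bourgain}.

\begin{lemma}\label{example}
Let $m$ be a sufficiently large integer and let $n=4m^7$. There is a polynomial $p$ in three variables with
\[
\|p\|_\infty\lesssim m^4
\quad\text{and}\quad
\sum_{\al\in\Lambda_n}|p_\al|\geq\tfrac12q\,m^8 .
\]
\end{lemma}

\begin{proof}
For $0\leq i,j<m$, let $K_{ij}$ be the set of $k\in K$ with
\[
2im^6\leq k_2<(2i+1)m^6,\qquad 2jm^6\leq k_3<(2j+1)m^6 .
\]
It has $m^{12}$ elements. The polynomials
\[
Z_{ij}=\frac1{qm^6}\sum_{k\in K_{ij}}\sum_r\pm z^{\al(k,r)}
\]
are orthonormal for any choice of signs.

On $K_{ij}$ each $k_t$ varies by less than $2m^6$. So $Z_{ij}$ is a polynomial of degree $\exp(O(m^6))$ in suitable powers of $z_1,z_2,z_3$. By \eqref{KSZ} and Khintchine's inequality, we can choose the signs so that
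\[
\|Z_{ij}\|_\infty\lesssim m^3
\quad\text{and}\quad
\|Z_{ij}\|_{L^8}\lesssim1 .
\]

Let $0<c<1/2$ be a small constant to be fixed below. On $\T^3$ define
\[
u_{ij}=\frac{c}{m^3}\sum_{i'<i,\ j'<j}|Z_{i'j'}|^2 .
\]
Form $H_{ij}$ from $u_{ij}$ by doubling the Fourier coefficients with $\al_1>0$ and deleting those with $\al_1<0$. Then $\operatorname{Re}H_{ij}=u_{ij}\geq0$, and the M.~Riesz theorem gives $\|H_{ij}\|_{L^4}\lesssim c/m$. Summing the absolute values of the coefficients gives the crude bound $|H_{ij}|\leq S$, where $S=q^2m^{12}$.

Let $O_{ij}=\sum_{l=0}^{10S}(-H_{ij})^l/l!$. Then $|O_{ij}-e^{-H_{ij}}|\leq e^{-S}$ on $\T^3$. Define
\[
p=\sum_{i,j}Z_{ij}O_{ij}.
\]

First we check that $p$ is an analytic polynomial. If $i=0$ or $j=0$, then $O_{ij}=1$. Otherwise, by \eqref{size}, the frequencies of $O_{ij}$ satisfy
\[
\al_1\geq0,\qquad|\al_2|\leq10S\,8^{(2i-1)m^6}Rq,\qquad|\al_3|\leq10S\,8^{(2j-1)m^6}Rq .
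\]
The frequencies of $Z_{ij}$ satisfy $\al_2\geq8^{2im^6}Rq$ and $\al_3\geq8^{2jm^6}Rq$. Since $S$ is bounded by a power of $m$, we have $10S\leq8^{m^6}$ for large $m$. So $Z_{ij}O_{ij}$ has no negative exponents.

Next we estimate the coefficients. Let $G=\sum_{i,j}Z_{ij}$, so that $\|G\|_{L^2}=m$. Since $|e^{-H}-1|\leq|H|$ when $\operatorname{Re}H\geq0$,
\[
\|p-G\|_{L^2}\leq\sum_{i,j}\|Z_{ij}\|_{L^4}\big(\|H_{ij}\|_{L^4}+e^{-S}\big)\lesssim cm+m^2e^{-S}.
\]
Fix $c$ so that $\|p-G\|_{L^2}\leq m/2$ for all large $m$. Then
\[
\frac1{qm^6}\sum_{\al\in\Lambda_n}|p_\al|\geq|\langle p,G\rangle|\geq\frac{m^2}2 .
\]

Finally we bound $p$ at a point $z\in\T^3$. Note that $|O_{ij}(z)|\leq2$. Call the pair $(i,j)$ \emph{large} if $|Z_{ij}(z)|>m^2$. The pairs that are not large contribute at most $2m^4$ to $|p(z)|$.

If there is a large pair $(i',j')$ with $i'<i$ and $j'<j$, then $u_{ij}(z)\geq cm$, and hence $|O_{ij}(z)|\leq e^{-cm}+e^{-S}$. All such pairs $(i,j)$ together contribute $O(1)$.

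At most one of the remaining large pairs lies on each diagonal $i-j=\text{constant}$. So there are fewer than $2m$ of them, and each contributes $O(m^3)$. Altogether $|p(z)|\lesssim m^4$.
\end{proof}

To prove Theorem \ref{separate}, let $m$ run over the sufficiently large powers of $2$. For each such $m$, put $n=4m^7$ and let $q_m$ be the corresponding value of $q$. Define
\[
w=\sum_m\frac{1}{q_m\,m^{15/4}}\,1_{\Lambda_{4m^7}} .
\]
By Theorem \ref{ineq}, every $f\in\mA_3$ satisfies
\[
\sum_\al w_\al|f_\al|\lesssim\sum_mm^{-1/4}<\infty .
\]
After multiplying $w$ by a constant, the left side is at most $1$ on $\mA_3$.

On the other hand, the polynomials of Lemma \ref{example} satisfy
\[
\sum_\al w_\al|p_\al|\gtrsim m^{1/4}\|p\|_\infty .
\]
So the continuous seminorms $g\mapsto\sum_{|\al|\leq N}w_\al|g_\al|$ on the tridisk algebra are not uniformly bounded. By the uniform boundedness principle, some $g$ in the unit ball of that algebra has $\sum_\al w_\al|g_\al|=\infty$. This proves Theorem \ref{separate}.

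\begin{thebibliography}{99}

\bibitem{Agler}
J.~Agler, \emph{On the representation of certain holomorphic functions defined on a polydisc}, Oper. Theory Adv. Appl. \textbf{48}, Birkh\"auser, Basel, 1990, 47--66.

\bibitem{AMbook}
J.~Agler and J.~E. McCarthy, \emph{Pick interpolation and Hilbert function spaces}, Graduate Studies in Mathematics \textbf{44}, Amer. Math. Soc., Providence, RI, 2002.

\bibitem{AMP}
V.~Allu, R.~Manna and S.~Pal, \emph{Bohr radius for Schur-Agler class}, preprint, 2026, arXiv:2612.13534.

\bibitem{Ando}
T.~And\^o, \emph{On a pair of commutative contractions}, Acta Sci. Math. (Szeged) \textbf{24} (1963), 88--90.

\bibitem{BC}
R.~C. Bose and S.~Chowla, \emph{Theorems in the additive theory of numbers}, Comment. Math. Helv. \textbf{37} (1962/63), 141--147.

\bibitem{Bourgain}
J.~Bourgain, \emph{New Banach space properties of the disc algebra and $H^\infty$}, Acta Math. \textbf{152} (1984), 1--48.

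\bibitem{dLKK}
K.~de Leeuw, J.-P. Kahane and Y.~Katznelson, \emph{Sur les coefficients de Fourier des fonctions continues}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{285} (1977), A1001--A1003.

\bibitem{dixon}
P.~G. Dixon, \emph{The von Neumann inequality for polynomials of degree greater than two}, J. London Math. Soc. (2) \textbf{14} (1976), 369--375.

\bibitem{hartz}
M.~Hartz, \emph{On von Neumann's inequality on the polydisc}, Math. Ann. \textbf{391} (2025); arXiv:2311.14548.

\bibitem{Kahane}
J.-P. Kahane, \emph{Some random series of functions}, second edition, Cambridge University Press, Cambridge, 1985.

\bibitem{Kis}
S.~V. Kislyakov, \emph{Fourier coefficients of boundary values of functions that are analytic in the disc and bidisc}, Trudy Mat. Inst. Steklov. \textbf{155} (1981), 77--94.

\bibitem{KX}
S.~V. Kislyakov and Q.~Xu, \emph{Real interpolation and singular integrals}, Algebra i Analiz \textbf{8} (1996), no.~4, 75--109; English translation in St. Petersburg Math. J. \textbf{8} (1997), 593--615.

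\bibitem{Knese}
G.~Knese, \emph{Three radii associated to Schur functions on the polydisk}, Proc. Amer. Math. Soc. Ser. B \textbf{12} (2025), 48--63.

\bibitem{Rudin}
W.~Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. \textbf{9} (1960), 203--227.

\bibitem{varo}
N.~Th. Varopoulos, \emph{On an inequality of von Neumann and an application of the metric theory of tensor products to operators theory}, J. Funct. Anal. \textbf{16} (1974), 83--100.

\bibitem{vN}
J.~von Neumann, \emph{Eine Spektraltheorie f\"ur allgemeine Operatoren eines unit\"aren Raumes}, Math. Nachr. \textbf{4} (1951), 258--281.

\bibitem{triples}
\emph{Von Neumann inequality cannot hold up to a universal constant for commuting triples}, preprint, 2026, arXiv:2612.33651.

\end{thebibliography}

\end{document}
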